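\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\EL}{\mathcal{EL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Xn}{X^{(n)}}
\newcommand{\Xb}{\overline{X}}

\title[Boundaries of mapping class groups]{Boundaries of mapping class groups: local connectivity and Menger compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an oriented surface of genus $g$ with $p$ punctures, and suppose that $n=3g+p-4\geq 1$. Let $Z$ be a visual boundary of the mapping class group of $S$: for instance, the $\mathcal Z$-boundary of Durham, Minsky and Sisto, or the boundary of any CAT(0) space on which a finite index subgroup acts geometrically. We prove that $Z$ is $(n-1)$-connected and locally $(n-1)$-connected, and that it is never locally $n$-connected. If $g\leq 1$, or if $S$ is closed of genus two, we show that $Z$ is homeomorphic to the $n$-dimensional universal Menger compactum. For all other surfaces it is not a Menger compactum. In particular, each Menger compactum of positive dimension is the boundary of a braid group modulo its center.
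\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,p}$ be a connected oriented surface of genus $g$ with $p$ punctures. We write $\Gamma(S)$ for its mapping class group, $\Gamma^*(S)$ for the extended mapping class group and $C(S)$ for the curve complex. We put
\[ n=3g+p-4 \]
and always assume $n\geq 1$. Thus $C(S)$ has dimension $n$, and the sphere $\PML$ of projective measured laminations has dimension $2n+1$. We denote by $\mu^m$ the universal Menger compactum of dimension $m$; the space $\mu^1$ is the Menger curve.

Papadopoulos \cite{Pa} showed that, with a few exceptional surfaces, a homeomorphism of the space of unmeasured foliations agrees with an element of $\Gamma^*(S)$ on a dense set. Ohshika \cite{Oh} showed that the two agree everywhere. Both proofs depend on the space not being Hausdorff, and one would like to know what the mapping class group looks like at infinity in a Hausdorff model. One such model is the subspace $\EL$ of ending laminations, which is the Gromov boundary of $C(S)$ \cite{MM1,Kl}. Gabai \cite{Ga} proved that $\EL$ is $(n-1)$-connected and locally $(n-1)$-connected, and that it is a N\"obeling space when $g=0$. The identification for $n=1$ is due to Hensel and Przytycki \cite{HP}.

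The space $\EL$ is not compact, and it ignores Dehn twists and all other reducible directions. The counterpart for a general group of the Gromov boundary is a $\mathcal Z$-boundary in the sense of Bestvina \cite{Be2}. Such boundaries of $\Gamma(S)$ were recently constructed by Durham, Minsky and Sisto \cite{DMS2} and by Hamenst\"adt \cite{Ham}. The first is the visual boundary of a metric which is CAT(0) up to bounded error. We shall call any boundary obtained in this way a \emph{visual boundary} of $\Gamma(S)$; see Definition \ref{def:visual}. By \cite[Theorem 1.7]{Be2} its dimension is $v-1$, where $v$ is the virtual cohomological dimension, computed by Harer \cite{Har}:
\begin{equation}\label{eq:vcd}
v=p-3\ \ (g=0),\qquad v=4g-5\ \ (p=0),\qquad v=4g-4+p\ \ (g,p>0).
\end{equation}
Our result is the following.

\begin{theorem}\label{th}
Let $Z$ be a visual boundary of $\Gamma(S)$.
\begin{enumerate}
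\item\label{i1} $Z$ is $(n-1)$-connected and locally $(n-1)$-connected. In particular, it is a locally connected continuum.
\item\label{i2} $Z$ is not locally $n$-connected.
\item\label{i3} If $g\leq1$ or $(g,p)=(2,0)$, then $Z$ is homeomorphic to $\mu^n$. In all other cases $Z$ is not homeomorphic to any $\mu^m$.
\end{enumerate}
\end{theorem}

For the surfaces in the first part of (\ref{i3}), the homeomorphism group of $Z$ is transitive \cite{Be1}, so the rigidity found in \cite{Pa,Oh} disappears. For these surfaces all visual boundaries are homeomorphic, which is false for CAT(0) groups in general \cite{CK}. In higher genus the boundary retains more information. By (\ref{i1}) and (\ref{i2}) its topology determines $n$, and its dimension gives $v$. Hence, among punctured surfaces of genus at least two, the homeomorphism type of $Z$ determines $S$.

The quotient of the braid group $B_m$ by its center has finite index in $\Gamma(S_{0,m+1})$. For $m\geq4$ it therefore has $\mu^{m-3}$ as a $\mathcal Z$-boundary. Earlier groups with Menger boundary include hyperbolic groups with boundary $\mu^3$ \cite{DO} and non-hyperbolic CAT(0) groups with boundary $\mu^1$ \cite{HHS}. To our knowledge, for $n\geq 1$ no $\mathcal Z$-boundary of $\Gamma(S)$ has been identified in the literature, or shown there to be locally connected. We do not obtain a topological model for $Z$ in the remaining cases, and we make no claim about the boundaries defined in \cite{DHS,Ham}.

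The proof of Theorem \ref{th} is completed in the last section. The main step is to construct a map of the $n$-skeleton of a model for the group which moves points a bounded distance and increases their distance from a base curve in $C(S)$. For this we combine Gabai's work with a compactness argument in the spirit of Bestvina and Mess \cite{BM}. The iterates of this map converge to a retraction onto $Z$, which gives (\ref{i1}). When $C(S)$ is $(n-1)$-connected, we insert Dehn twists between two iterates to make $n$-discs in $Z$ disjoint, and we apply Bestvina's characterization of $\mu^n$. For (\ref{i2}) we use spheres which link the fixed set of a reflection of $S$ in Teichm\"uller space. Powers of a Dehn twist shrink these spheres without moving the limit set that they link. This last step is a higher dimensional version of the mechanism by which Mihalik and Ruane \cite{MR} found CAT(0) boundaries that are not locally connected.

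\section{Visual boundaries}

Let $G$ be a torsion-free subgroup of finite index in $\Gamma(S)$. Let $X$ be a contractible simplicial complex on which $G$ acts freely, simplicially and cocompactly, for example a triangulated thick part of Teichm\"uller space. Its $n$-skeleton is denoted by $\Xn$. Fix a point $o\in X$ and a relatively compact set $X_0\ni o$ meeting each orbit exactly once. For $x\in X$, let $\bar x\in G$ be the element with $x\in\bar xX_0$.

Let $d$ be a left invariant metric on $G$ for which the identity is a quasi-isometry to a word metric. For $x,y\in X$ we write $d(x,y)=d(\bar x,\bar y)$ and $|x|=d(o,x)$. By cocompactness, $X$ is \emph{uniformly contractible}: each subset of diameter at most $R$ is contractible in a subset whose diameter is bounded in terms of $R$.

\begin{definition}[$\mathcal Z$-structure]
A \emph{$\mathcal Z$-structure} is a compactification $\Xb=X\sqcup Z$, with a metric $\rho$, such that:
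\begin{itemize}
\item $\Xb$ is a finite dimensional absolute retract;
\item there is a homotopy $\psi_t:\Xb\to\Xb$ with $\psi_0=\mathrm{id}$ and $\psi_t(\Xb)\subset X$ for $t>0$;
\item the $\rho$-diameters of the $G$-translates of any compact subset of $X$ tend to $0$.
\end{itemize}
\end{definition}

\begin{definition}[Roughly CAT(0) metric]
The metric $d$ is \emph{roughly CAT(0)} if there is a constant $C$ such that any six points lie within distance $C$ of the image of a $(1,C)$-quasi-isometric embedding of some CAT(0) space.
\end{definition}

For such a metric there is a constant $B$ such that each $x\in X$ is joined to $o$ by a sequence $o=y_0,\dots,y_l=x$ with $\big|d(y_i,y_j)-|i-j|\big|\leq B$. We choose one and denote it by $[o,x]$.

\begin{definition}[Visual boundary]\label{def:visual}
The space $Z$ of a $\mathcal Z$-structure is a \emph{visual boundary} of $\Gamma(S)$ if, for some roughly CAT(0) metric $d$, the space $\Xb$ has the cone topology. This means that two sequences $x_i,y_i\to\infty$ in $X$ satisfy $\rho(x_i,y_i)\to0$ if and only if there are points
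\begin{equation}\label{eq:cone}
x_i'\in[o,x_i],\quad y_i'\in[o,y_i]\quad\text{with}\quad |x_i'|\to\infty,\quad d(x_i',y_i')/|x_i'|\to0 .
\end{equation}
\end{definition}

\begin{example}
Durham, Minsky and Sisto construct an invariant roughly CAT(0) metric on $\Gamma(S)$ for every $S$, and prove that its visual compactification yields a $\mathcal Z$-structure on a Rips complex \cite[\S\S 1.1, 3, 5, 7]{DMS2}. Similarly, if a finite index subgroup of $\Gamma(S)$ acts geometrically on a proper CAT(0) space, the usual boundary of that space is an example. In both cases points at infinity are close when the paths from $o$ fellow-travel on a long initial segment, up to a fixed sublinear error. By convexity, this is condition \eqref{eq:cone}. In both cases the boundary can be transferred to $X$; see \cite[Lemma 1.4]{Be2} and \cite{GM}.
\end{example}

From now on a visual boundary $Z$ is fixed, together with $G$, $X$ and $d$.

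\begin{lemma}\label{lem:skeleton}
Let $K$ be a compact metric space of dimension at most $n$ and let $\varphi:K\to\Xb$ be continuous. There is a continuous map $K\to\Xn\cup Z$ which equals $\varphi$ on $\varphi^{-1}(Z)$ and sends $\varphi^{-1}(\sigma)$ into $\sigma$ for every closed simplex $\sigma$ of $X$. The same holds for a map to $X$ from a locally finite complex of dimension at most $n$.
\end{lemma}

\begin{proof}
Treat the simplices $\sigma$ of dimension greater than $n$ in decreasing order of dimension. On $\varphi^{-1}(\sigma)$, replace $\varphi$ by an extension, with values in the sphere $\partial\sigma$, of its restriction to $\varphi^{-1}(\partial\sigma)$. Such an extension exists because $\dim K\leq\dim\partial\sigma$. Continuity at $\varphi^{-1}(Z)$ is preserved since the $\rho$-diameters of the simplices tend to $0$.
\end{proof}

We refer to this operation as \emph{pushing into the $n$-skeleton}. The next lemma will be used only in Section \ref{s:refl}. Put $\beta_x(w)=d(w,x)-|x|$.

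\begin{lemma}\label{lem:horo}
There is a constant $C_1$ such that, if $x_i$ and $y_i$ converge to the same point of $Z$, then $\limsup_i|\beta_{x_i}(w)-\beta_{y_i}(w)|\leq C_1$ for every $w\in X$.
\end{lemma}

\begin{proof}
Take $x_i',y_i'$ as in \eqref{eq:cone}. For each $i$, represent $o,w,x_i,y_i,x_i',y_i'$ by points of a CAT(0) space, changing their distances by at most $3C$, and work in that space. The triangle inequality for $o,x_i',x_i$ is an equality up to a bounded error. By Euclidean comparison, $x_i'$ is within $O(\sqrt{|x_i'|})$ of the geodesic $t\mapsto x_i(t)$ from $o$ to $x_i$. The same holds for $y_i'$. By convexity, the distance from $x_i(t)$ to $y_i(t)$ tends to $0$ for each fixed $t$. By comparison again, $d(w,x_i(t))-t$ differs from $d(w,x_i)-d(o,x_i)$ by an amount which tends to $0$ as $t\to\infty$, uniformly in $i$, and likewise for $y_i$. Thus the difference in the statement tends to $0$ when computed in the CAT(0) spaces, and we may take $C_1=12C$.
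\end{proof}

\section{Rays in the mapping class group}

Fix a vertex $c$ of $C(S)$, and let $d_C$ be the distance in the $1$-skeleton, which is Gromov hyperbolic \cite{MM1}. Gromov products $(\cdot|\cdot)$ on $C(S)\cup\EL$ are based at $c$. For $x\in X$ put
\[ \pi(x)=\bar xc,\qquad h(x)=d_C(c,\pi(x)). \]
The map $\pi$ is equivariant and coarsely Lipschitz. We call $h(x)$ the \emph{height} of $x$.

Fix a marking containing $c$. For an essential subsurface $Y$, let $d_Y(x,y)$ be the distance between the projections to $C(Y)$ of the images of this marking by $\bar x$ and $\bar y$. We use two theorems of Masur and Minsky \cite{MM2}. By the \emph{bounded geodesic image theorem}, there is $M$ such that $d_Y(x,y)\leq M$ whenever $Y\neq S$ and a geodesic from $\pi(x)$ to $\pi(y)$ stays at distance at least $3$ from $\partial Y$. By the \emph{distance formula}, for every large enough threshold, $d(x,y)$ agrees up to additive and multiplicative constants with the sum of those $d_Y(x,y)$ that exceed the threshold.

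\begin{definition}[$L$-ray]
An \emph{$L$-ray} is a sequence $(x_j)_{j\geq0}$ in $X$ with $d(x_j,x_{j+1})\leq L$ and $h(x_{j+1})\geq h(x_j)+1$ for all $j$.
\end{definition}

A geodesic from $c$ to $\pi(x_0)$, followed by the points $\pi(x_j)$, is then a quasi-geodesic whose constants depend only on $L$. Its limit in $\EL$ is the \emph{end} of the ray. For $y\in X$, let $q(y)$ be an index $j$ which minimizes $d_C(\pi(y),\pi(x_j))$. Note that $q(o)=0$ and $q(x_j)=j$. The following contraction property is essentially due to Behrstock \cite{Beh}.

\begin{lemma}\label{lem:contract}
There is $b=b(L)$ such that, for any $L$-ray and any $y,z\in X$,
\[ |q(y)-q(z)|\geq b\quad\Longrightarrow\quad d(y,x_{q(y)})\leq b\,d(y,z)+b. \]
\end{lemma}

\begin{proof}
All constants depend only on $L$. Put $y'=x_{q(y)}$, and let $w=x_j$, where $j$ lies between $q(y)$ and $q(z)$ and $|j-q(y)|$ is a large constant. By hyperbolicity, a geodesic from $\pi(y)$ to $\pi(y')$ is at distance more than $10$ from a geodesic from $\pi(w)$ to $\pi(z)$. So for $Y\ne S$, either $d_Y(y,y')\leq M$ or $d_Y(w,z)\leq M$. Since $d(y',w)$ is bounded, in both cases
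\[ d_Y(y,y')\leq d_Y(y,z)+M' \]
for a constant $M'$. This also holds for $Y=S$, because a geodesic from $\pi(y)$ to $\pi(z)$ passes near $\pi(y')$. The distance formula gives the conclusion.
\end{proof}

\begin{lemma}\label{lem:sqrt}
There is $b_1=b_1(L)$ such that, for any $L$-ray and any $i\leq j$, the path $[o,x_j]$ passes within $b_1\sqrt{|x_i|+1}$ of $x_i$.
\end{lemma}

\begin{proof}
A tail of an $L$-ray is an $L$-ray, so we may assume $i=0$. Put $R=|x_0|+1$ and $D=D_0\sqrt R$, where $D_0$ is large in terms of $L$, $b$ and $B$. Let $y_0,y_1,\dots$ be the points of $[o,x_j]$, and let $l$ be the first index with $d(y_l,x_{q(y_l)})\leq D$. It exists because the path ends on the ray. If $k<l$ and $k\leq k'\leq k+D/2b$, then Lemma \ref{lem:contract} gives $|q(y_k)-q(y_{k'})|<b$. Therefore $q(y_l)\leq b(1+4bl/D)$, and
\[ d(y_l,x_0)\leq D+Lb+4Lb^2l/D. \]
We also have $l\leq R+B+d(y_l,x_0)$. Since $4Lb^2/D\leq1/2$, these inequalities give $d(y_l,x_0)=O(D+R/D)=O(\sqrt R)$.
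\end{proof}

\begin{proposition}\label{prop:rays}
Fix $L$.
\begin{enumerate}
\item\label{r1} The $\rho$-diameter of an $L$-ray $(x_j)$ tends to $0$, uniformly, as $|x_0|\to\infty$. In particular every $L$-ray converges to a point of $Z$.
\item\label{r2} Two $L$-rays with the same limit in $Z$ have the same end in $\EL$.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (\ref{r1}) follows from Lemma \ref{lem:sqrt} and condition \eqref{eq:cone}.

For (\ref{r2}), let $(x_j)$ and $(y_j)$ be the rays, and take $x_j',y_j'$ as in \eqref{eq:cone}. For large $j$ there is $i\leq j$ such that $|x_i|$ differs from $|x_j'|$ by at most $L+2B$. By Lemma \ref{lem:sqrt}, $d(x_j',x_i)=O(\sqrt{|x_j'|})$. In the same way $y_j'$ is within $O(\sqrt{|x_j'|})$ of some $y_k$. As $|x_i|=O(i)$, we obtain pairs $(i,k)$ with $i\to\infty$ and $d(x_i,y_k)/i\to0$. If the ends were distinct, the products $(\pi(x_i)|\pi(y_k))$ would be bounded, and so $d_C(\pi(x_i),\pi(y_k))\geq i-O(1)$. This is impossible, since $\pi$ is coarsely Lipschitz.
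\end{proof}

\section{Retracting the $n$-skeleton onto the boundary}

We first recall what we need from Gabai's paper. Fix a complete hyperbolic metric of finite area on $S$. Say that two geodesic laminations are \emph{$\epsilon$-near} if some tangent line of one is within $\epsilon$ of some tangent line of the other in the projective tangent bundle. For points of $\PML$ this refers to the supports. A map $\varphi'$ is an \emph{$\epsilon$-approximation} of a map $\varphi$ with the same domain if each $\varphi'(t)$ is $\epsilon$-near $\varphi(s)$ for some $s$ within $\epsilon$ of $t$.

\begin{theorem}[Gabai \cite{Ga}]\label{th:gabai}
The space $\EL$ is $(n-1)$-connected and locally $(n-1)$-connected. Moreover, let $K$ be a ball of dimension at most $n$ and let $\epsilon>0$. Every continuous map $K\to\EL$ has a continuous $\epsilon$-approximation $K\to\PML$, and every generic PL map $K\to\PML$ has a continuous $\epsilon$-approximation $K\to\EL$.
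\end{theorem}

The second part is contained in the approximation lemmas of \cite[\S13]{Ga}. Generic PL maps are dense among continuous maps.

For $\lambda\in\EL$ and $\lambda_i$ in $\EL$ or in $\PML$, write $\lambda_i\to\lambda$ if every Hausdorff limit of a subsequence of the supports contains $\lambda$. In $\EL$ this is the usual convergence. For a sequence in $\PML$ it means that all accumulation points are supported on $\lambda$; see \cite[\S1]{Ga}. The closure of any leaf of a compact lamination containing $\lambda$ contains $\lambda$. Consequently,
\begin{equation}\label{eq:near}
\text{if $\lambda_i\to\lambda$, and $\lambda_i'$ is $\epsilon_i$-near $\lambda_i$ with $\epsilon_i\to0$, then $\lambda_i'\to\lambda$.}
\end{equation}

\begin{lemma}\label{lem:point}
For every $\zeta\in\EL$, the space $\EL\setminus\{\zeta\}$ is $(n-1)$-connected.
\end{lemma}

\begin{proof}
Let $K$ be a ball of dimension at most $n$ and let $\varphi:\partial K\to\EL\setminus\{\zeta\}$ be continuous. By Theorem \ref{th:gabai} and \eqref{eq:near}, there are maps $\varphi_i:\partial K\to\PML$ such that $\varphi_i(t_i)\to\varphi(t)$ whenever $t_i\to t$. The projective measures on $\zeta$ form a simplex $\Delta$ of dimension at most $n$ in a train track chart, and $\varphi_i$ misses $\Delta$ for large $i$. Since $\dim\PML=2n+1$, general position allows us to extend $\varphi_i$, after a perturbation of size less than $1/i$, to a generic PL map $K\to\PML\setminus\Delta$.

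By \eqref{eq:near} and compactness, there is $\epsilon_i<1/i$ such that no value of $\varphi_i$ is $\epsilon_i$-near $\zeta$. We also require that $\varphi_i$ sends $\epsilon_i$-close points to $1/i$-close points. An $\epsilon_i$-approximation $\varphi_i':K\to\EL$ of $\varphi_i$ then misses $\zeta$, and by \eqref{eq:near} its restriction to $\partial K$ converges uniformly to $\varphi$. The metrizable space $\EL\setminus\{\zeta\}$ is locally $(n-1)$-connected and $\dim\partial K\leq n-1$. So for large $i$ this restriction is homotopic to $\varphi$ in that space, and $\varphi$ is null-homotopic.
\end{proof}

\begin{lemma}\label{lem:fill}
There is $\kappa$ such that every map $\varphi$ from a sphere of dimension at most $n$ to $X$ extends to the ball in such a way that $\pi$ sends the image of the ball into the $\kappa$-neighborhood of the union of the geodesics joining values of $\pi\circ\varphi$.
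\end{lemma}

\begin{proof}
By \cite{DMS1}, $\Gamma(S)$ has a bicombing by uniform hierarchy paths. Thus paths with nearby endpoints fellow-travel synchronously, and each path projects into a uniform neighborhood of a geodesic of $C(S)$. Triangulate the sphere $\Sigma$ so finely that the images of the simplices have diameter bounded by a constant depending only on $X$ and $d$. Join the image of one vertex to the images of all vertices by combing paths. This defines a map on the vertices of a product cell structure on $\Sigma\times[0,N]$. We let the map be constant on one end and equal to $\varphi$ on the other. The part of each cell on which the map is defined has uniformly bounded image. By uniform contractibility the map extends, skeleton by skeleton, so that each cell has uniformly bounded image.
\end{proof}

\begin{definition}[Track]
A \emph{track} on a finite subcomplex $P$ of $X$ is a pair of continuous maps $F:P\times[0,1)\to X$ and $F_1:P\to\EL$ such that $F(x,0)=x$, and $\pi(F(x_i,t_i))\to F_1(x)$ in $C(S)\cup\EL$ whenever $(x_i,t_i)\to(x,1)$. The compact set $F_1(P)$ is the \emph{end} of the track.
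\end{definition}

\begin{lemma}\label{lem:extend}
Let $\sigma$ be a simplex of $\Xn$. Every track on $\partial\sigma$ extends to a track on $\sigma$. If its end misses a point $\zeta\in\EL$, then the extension can be chosen with end missing $\zeta$.
\end{lemma}

\begin{proof}
Extend $F_1$ by Theorem \ref{th:gabai} or by Lemma \ref{lem:point}. Choose a locally finite triangulation of $\sigma\times[0,1)$ in which $\sigma\times\{0\}\cup\partial\sigma\times[0,1)$ is a subcomplex and the diameters of the simplices tend to $0$ as $t\to1$. Send each vertex $(x,t)$ outside this subcomplex to a point $y$ with $(\pi(y)|F_1(x))\geq1/(1-t)$. Extend over the skeleta using Lemma \ref{lem:fill}. If two sequences converge to a point of $\EL$, so do the geodesics joining them. By induction on the dimension, the projected images of simplices converging to $(x,1)$ therefore converge to $F_1(x)$.
\end{proof}

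\begin{proposition}\label{prop:push}
There are a constant $L$ and a continuous map $f:\Xn\to\Xn$ such that $d(x,f(x))\leq L$ and $h(f(x))\geq h(x)+1$ for all $x$.
\end{proposition}

\begin{proof}
Choose representatives of the finitely many orbits of simplices. Each simplex is uniquely $\sigma=a_\sigma\sigma_0$, with $a_\sigma\in G$ and $\sigma_0$ a representative. Put $c_\sigma=a_\sigma^{-1}c$. Translating a track on $\sigma$ or $\partial\sigma$ by $a_\sigma^{-1}$ gives a track on $\sigma_0$ or $\partial\sigma_0$, which we call its \emph{normalization}. By induction on the dimension we construct tracks on all simplices of $\Xn$, compatible with restriction to faces, such that:
\begin{enumerate}
\item[(a)] there are only finitely many normalized tracks;
\item[(b)] the products $(c_\sigma|\lambda)$ are bounded, for all $\sigma$ and all $\lambda$ in the end of the normalized track of $\sigma$.
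\end{enumerate}

Suppose that this has been done in dimensions less than $j$. For a face $\sigma'$ of a $j$-simplex $\sigma$, the element $a_\sigma^{-1}a_{\sigma'}$ lies in a fixed finite set and takes $c_{\sigma'}$ to $c_\sigma$. Hence the tracks on the boundaries of the $j$-simplices satisfy (a) and (b). Fix a representative $\sigma_0$ and one of the normalized tracks on $\partial\sigma_0$; this track is empty if $j=0$. Let $Q$ be the set of the curves $c_\sigma$ for the simplices $\sigma$ which give this track. Let $Q'\subset\EL$ be the closed set of accumulation points of $Q$. By (b), $Q'$ is disjoint from the end of the track.

Choose any extension to $\sigma_0$, and let $E$ be its end. For each $\zeta\in E\cap Q'$, Lemma \ref{lem:extend} gives another extension, whose end $E_\zeta$ misses $\zeta$. As $E_\zeta$ is compact, $\zeta$ has an open neighborhood $U_\zeta$ in $C(S)\cup\EL$ whose points have bounded Gromov products with the points of $E_\zeta$. Finitely many of the $U_\zeta$ cover the compact set $E\cap Q'$. The elements of $Q$ outside these finitely many sets do not accumulate at any point of $E$, so their Gromov products with the points of $E$ are bounded. If $c_\sigma$ lies in one of the chosen $U_\zeta$, use the corresponding extension for $\sigma$. Otherwise use the first one. This completes the induction.

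The tracks fit together to a map $F:\Xn\times[0,1)\to X$. For $x\in\sigma$, put $y=a_\sigma^{-1}F(x,t)$ and $\lambda=a_\sigma^{-1}F_1(x)$. By (a), $(\pi(y)|\lambda)$ and $h(y)$ tend to infinity as $t\to1$, uniformly in $x$. By (b) and hyperbolicity, $(c_\sigma|\pi(y))$ is then uniformly bounded for $t$ close to $1$. Now
\[ h(F(x,t))=d_C(c_\sigma,\pi(y))=d_C(c,c_\sigma)+h(y)-2(c_\sigma|\pi(y)), \]
and $d_C(c,c_\sigma)$ differs from $h(x)$ by a bounded amount. So $h(F(x,t))-h(x)\to\infty$ uniformly as $t\to1$. For fixed $t$, the distance $d(x,F(x,t))$ is bounded, by (a). Take $t$ close to $1$ and push $F(\cdot,t)$ into the $n$-skeleton.
\end{proof}

We fix such a map $f$ and such a constant $L$. Every forward orbit of $f$ is an $L$-ray.

\begin{corollary}\label{cor:retract}
The iterates $f^j$ converge uniformly, for $\rho$, to a map $r:\Xn\to Z$. Extended by the identity of $Z$, this map is a continuous retraction of $\Xn\cup Z$ onto $Z$.
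\end{corollary}

\begin{proof}
Since $h(f^j(x))\geq j$, we have $|f^j(x)|\to\infty$ uniformly. Proposition \ref{prop:rays}(\ref{r1}) shows that the sequence $f^j$ is uniformly Cauchy, and that $\rho(x,r(x))\to0$ as $|x|\to\infty$.
\end{proof}

\section{Disjoint discs in the boundary}

In this section we assume that $g\leq1$ or $(g,p)=(2,0)$. By Harer's theorem \cite{Har}, $C(S)$ is then $(n-1)$-connected.

\begin{lemma}\label{lem:twist}
There is a constant $A$ with the following property. For every $N$ there is a continuous map $\tau:\Xn\to\Xn$, at bounded distance from the identity, such that for all $x$
\[ d(x,\tau(x))\geq N\qquad\text{and}\qquad d_C(\pi(x),\pi(\tau(x)))\leq A. \]
\end{lemma}

\begin{proof}
As $G$ acts freely on $X$ and $C(S)$ is $(n-1)$-connected, there is an equivariant continuous map $s:\Xn\to C(S)$. Let $s_\gamma(x)$ be the barycentric coordinate of $s(x)$ at the curve $\gamma$. There is a finite set $\mathcal F$ of curves such that $s_\gamma(x)>0$ implies $\gamma\in\bar x\mathcal F$. Choose $m\geq 1$ such that the $m$-th power $t_\gamma$ of every Dehn twist lies in $G$. For a positive integer $l$, define the multitwist
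\[ u_x=\prod_\gamma t_\gamma^{\lfloor l s_\gamma(x)\rfloor}. \]
Then $\bar x^{-1}u_x\bar x$ is a multitwist about curves of $\mathcal F$. Its exponents are at most $l$, and one of them is at least $\lfloor l/(n+1)\rfloor$. So $d(x,u_xx)$ is bounded for each $l$, and tends to infinity with $l$, uniformly in $x$. Since $u_x$ fixes a curve of $\bar x\mathcal F$, the distance $d_C(\pi(x),\pi(u_xx))$ is bounded independently of $l$.

Subdivide $\Xn$ so that each $s_\gamma$ varies by less than $1/l$ on each simplex. If $x$ and $y$ lie in one simplex, then all the curves occurring in $u_x$ or $u_y$ satisfy $s_\gamma(y)>0$, and the two exponents of each curve differ by at most one. So $d(u_xx,u_yy)$ is bounded independently of $l$. Put $\tau(x)=u_xx$ at the vertices, extend by uniform contractibility, and push into the $n$-skeleton. Then $d(\tau(x),u_xx)$ is bounded independently of $l$ and $x$, and it suffices to take $l$ large.
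\end{proof}

\begin{proposition}\label{prop:ddp}
Any two continuous maps $\varphi_1,\varphi_2$ from the $n$-ball to $Z$ can be uniformly approximated by continuous maps to $Z$ with disjoint images.
\end{proposition}

\begin{proof}
Push $\psi_t\circ\varphi_1$ and $\psi_t\circ\varphi_2$ into the $n$-skeleton, for small $t>0$. We get maps $w_1,w_2$ to $\Xn$ such that $rw_1$ and $rw_2$ are as close as we wish to $\varphi_1$ and $\varphi_2$. Let $\tau$ be given by Lemma \ref{lem:twist}, for a constant $N$ which will depend only on $L$ and $A$. Since $\tau$ moves points a bounded distance, $r\tau f^jw_2$ converges uniformly to $rw_2$ as $j\to\infty$. We claim that for large $j$ its image is disjoint from that of $rw_1$.

Otherwise there are points $y_0$ and $x_0$, in the images of $w_1$ and $w_2$ respectively, with the following property. If
\[ y_i=f^i(y_0),\qquad x_i=f^i(x_0),\qquad z_i=f^i(\tau(x_j)), \]
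then the $L$-rays $(y_i)$ and $(z_i)$ have the same limit in $Z$. By Proposition \ref{prop:rays}(\ref{r2}) they have the same end. In the rest of the proof, ``bounded'' means bounded in terms of $L$ and $A$. We take an integer $k$ which is large in terms of $L$ and $A$, and then take $j$ large compared with $k$ and with the heights of all values of $w_1$ and $w_2$.

The quasi-geodesics issuing from $c$ which are associated with $(y_i)$ and $(z_i)$ are at bounded Hausdorff distance. Since $h(z_0)\geq j-A$, there is $i\geq k$ such that $\pi(y_i)$ is at bounded distance from $\pi(z_0)$. Comparing heights, we see that $\pi(y_{i+k})$ is at bounded distance from some $\pi(z_l)$. We have $d_C(\pi(y_i),\pi(y_{i+k}))\geq k$, so for $k$ large enough the indices $q(y_i)$ and $q(y_{i+k})$ relative to the ray $(z_l)$ differ by at least $b$. Also $q(y_i)$ is bounded and $d(y_i,y_{i+k})\leq Lk$. By Lemma \ref{lem:contract}, $d(y_i,z_0)$ is bounded.

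The point $\pi(y_i)$ is also at bounded distance from $\pi(x_j)$. So the quasi-geodesics from $c$ to these two points are at bounded Hausdorff distance. As $j$ is large, $\pi(y_{i-k})$ is at bounded distance from some $\pi(x_l)$. Apply Lemma \ref{lem:contract} to the ray $(x_l)$ and to the points $y_i$, $y_{i-k}$. This time $|q(y_i)-j|$ is bounded, and we conclude that $d(y_i,x_j)$ is bounded.

Therefore $d(x_j,\tau(x_j))=d(x_j,z_0)$ is bounded in terms of $L$ and $A$. This is a contradiction if $N$ exceeds that bound.
\end{proof}

\section{Reflections and small essential spheres}\label{s:refl}

In this section we assume that $g\geq1$. Take a trivalent tree with $g+p$ leaves in a plane in $\R^3$, and attach small planar loops at $g$ of the leaves. Realize $S$ as the boundary of a symmetric regular neighborhood of this graph, punctured at the tips of the other $p$ leaves. Let $\iota\in\Gamma^*(S)$ be the class of the reflection in the plane. The meridians of the $n+1$ edges which do not lead to punctures form a pants decomposition $P$, and $\iota$ preserves each curve of $P$. The fixed circle inside one of the loops is an essential curve. We take it as our base curve $c$.

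Let $T\in G$ be a positive power of the Dehn twist about $c$. Let $V\cong\mathbb Z^{n+1}$ be a subgroup of $G$ generated by positive powers of the twists about the curves of $P$. Let $H$ be the group of elements of $G$ which commute with $\iota$ and fix $c$. It commutes with $T$. It has finite index in the centralizer of $\iota$ in $G$. Indeed, by uniqueness of Teichm\"uller maps, isotopic anticonformal involutions are conjugate by a homeomorphism isotopic to the identity, so the centralizer permutes the classes of the fixed circles.

If $a\in V\cup\langle T\rangle$ and $k\in H$, then $\iota(k^{-1}a)\iota^{-1}=k^{-1}a^{-1}$. In a word metric of $\Gamma^*(S)$, the length of $a^2=(k^{-1}a^{-1})^{-1}(k^{-1}a)$ is thus at most twice that of $k^{-1}a$, plus a constant. Groups of multitwists are undistorted, by the distance formula. Together with the triangle inequality, this gives a constant $C_2$ such that
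\begin{equation}\label{eq:transverse}
|ao|+|ko|\leq C_2\,d(ao,ko)+C_2\qquad(a\in V\cup\langle T\rangle,\ k\in H).
\end{equation}
Let $\Lambda\subset Z$ be the closed set of accumulation points of the orbit $Ho$.

\begin{lemma}\label{lem:pole}
The sequence $T^jo$ has an accumulation point in $Z\setminus\Lambda$.
\end{lemma}

\begin{proof}
Let $\ell=\lim|T^mo|/m$, which is positive. As in \cite{Ka}, choose $j_i\to\infty$ such that the unbounded sequence $|T^jo|-(\ell-1/i)j$ is larger at $j_i$ than at all smaller $j\geq0$. Then $\beta_{T^{j_i}o}(T^mo)\leq-(\ell-1/i)m$ for $0\leq m\leq j_i$. After passing to a subsequence, $T^{j_i}o$ converges to a point $z\in Z$. Suppose that $k_io\to z$ with $k_i\in H$. By Lemma \ref{lem:horo},
\begin{equation}\label{eq:slope}
\limsup_i\beta_{k_io}(T^mo)\leq-\ell m+C_1\qquad\text{for every }m\geq0.
\end{equation}

Write $k=k_i$ and $R=|ko|$, and put
\[ s(m)=\big(d(T^mo,ko)^2-R^2\big)/m. \]
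In a CAT(0) space, the sum of the squares of the diagonals of a quadrilateral is at most the sum of the squares of the sides. Apply this to a model of the points $o$, $T^mo$, $ko$, $T^{-m}ko$. Since $k$ commutes with $T$, we get, for $1\leq m\leq R/\ell$,
\[ R^2+d(T^{2m}o,ko)^2\leq2\,d(T^mo,ko)^2+2|T^mo|^2+O(R), \]
that is,
\begin{equation}\label{eq:double}
s(2m)\leq s(m)+|T^mo|^2/m+O(R/m).
\end{equation}

Let $0<\eta<1$. Choose $m_0\geq1/\eta$ such that $|T^mo|^2\leq(\ell^2+\eta)m^2$ for $m\geq m_0$. By \eqref{eq:slope}, for large $i$ we have $s(m)\leq-2\ell R+O(\eta R)$ for all $m\in[m_0,2m_0]$. Here and below the implied constants do not depend on $\eta$ or $i$. Choose such an $m$, and an integer $l\geq0$, so that $m'=2^lm$ satisfies $0\leq R-\ell m'\leq R/m_0$. Adding the inequalities \eqref{eq:double} for $m,2m,\dots,m'/2$ gives $s(m')\leq-2\ell R+\ell^2m'+O(\eta R)$. Hence
\[ d(T^{m'}o,ko)^2=R^2+m's(m')\leq(R-\ell m')^2+O(\eta R^2)=O(\eta R^2). \]
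For small $\eta$ and large $i$ this contradicts \eqref{eq:transverse}. So $z\notin\Lambda$.
\end{proof}

\begin{lemma}\label{lem:link}
There are a closed set $W\subset X$, contained in a bounded neighborhood of $Ho$, and a map $\varphi$ from the $n$-sphere to $\Xn$, such that for every $l\geq0$ the map $f^l\varphi$ misses $W$ and is not null-homotopic in $X\setminus W$.
\end{lemma}

\begin{proof}
The Fenchel--Nielsen twists along $P$ define a free action $\mathrm{tw}$ of $\R^{n+1}$ on the Teichm\"uller space $\mathcal T$ of $S$. We normalize it so that integer vectors act as multitwists. Its orbits are the level sets of the lengths of the curves of $P$. The class $\iota$ preserves each orbit, and $\iota\circ\mathrm{tw}_u=\mathrm{tw}_{-u}\circ\iota$. So the equation $Y=\mathrm{tw}_{\theta(Y)}(\iota Y)$ defines a continuous map $\theta:\mathcal T\to\R^{n+1}$. Its zero set is the fixed set of $\iota$, and $\theta(\mathrm{tw}_uY)=\theta(Y)+2u$.

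Choose a $G$-equivariant continuous map $e:X\to\mathcal T$, and let $W$ be the zero set of $\theta\circ e$. For $x\in W$, the element $\bar x^{-1}\iota\bar x$ fixes a point of the relatively compact set $e(X_0)$, so it takes only finitely many values. Thus $\bar x$ lies in finitely many cosets $Ha$, and $W$ lies in a bounded neighborhood of $Ho$. As $H$ fixes $c$, the height is bounded on $W$.

Let $V$ act on $\R^{n+1}$ by the translations corresponding to its multitwists, and choose a $V$-equivariant continuous map $\R^{n+1}\to X$. Its composition with $\theta\circ e$ is at bounded distance from $u\mapsto2u$. So its restriction to a large round sphere is not null-homotopic in $X\setminus W$. By \eqref{eq:transverse}, the distance from the image of this sphere to $W$ tends to infinity with the radius. Take a large radius and push into the $n$-skeleton to obtain $\varphi$.

By uniform contractibility, $f$ is homotopic in $X$ to the inclusion of $\Xn$ by a homotopy which moves points a bounded distance. This gives homotopies from $f^l\varphi$ to $f^{l+1}\varphi$. Since $h\circ f^l\geq l$, they miss $W$ for all $l$ larger than some $l_0$ which is independent of $\varphi$. Those with $l\leq l_0$ also miss $W$ if the radius is large enough.
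\end{proof}

\begin{proposition}\label{prop:sharp}
If $g\geq1$, then $Z$ is not locally $n$-connected.
\end{proposition}

\begin{proof}
Let $T^{j_i}o\to z\in Z\setminus\Lambda$, by Lemma \ref{lem:pole}, and take $W$ and $\varphi$ from Lemma \ref{lem:link}. Since $T$ fixes $c$, it preserves heights and takes $L$-rays to $L$-rays. By Proposition \ref{prop:rays}(\ref{r1}), for each $i$ the maps $T^{j_i}f^l\varphi$ converge uniformly, as $l\to\infty$, to a map $\varphi_i$ from the $n$-sphere to $Z$. The images of the maps $T^{j_i}\varphi$ shrink to $z$. By the same proposition, so do the images of the $\varphi_i$.

Suppose that $Z$ is locally $n$-connected at $z$. Then some $\varphi_i$ is null-homotopic in $Z\setminus\Lambda$. Put $j=j_i$. Since $T^jHo=HT^jo$, the closed set $T^jW$ lies in a bounded neighborhood of $Ho$, and its accumulation points in $Z$ belong to $\Lambda$. So
\[ U=\Xb\setminus(\Lambda\cup T^jW) \]
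is open in $\Xb$, and is therefore an absolute neighborhood retract. For large $l$, the map $T^jf^l\varphi$ is homotopic in $U$ to $\varphi_i$, and hence to a constant. Composing with $\psi_t$ for small $t$ shows that it is null-homotopic in $U\cap X=X\setminus T^jW$. This contradicts Lemma \ref{lem:link}.
\end{proof}

\section{Proof of Theorem \ref{th}}

We start with Statement (\ref{i1}). Let $K$ be a compact metric space of dimension at most $n$, and consider a continuous map to $Z$ from a closed subset of $K$. Since $\Xb$ is an absolute retract, it extends to a map $K\to\Xb$. Push this extension into the $n$-skeleton by Lemma \ref{lem:skeleton}, and compose with the retraction of Corollary \ref{cor:retract}. We obtain an extension $K\to Z$. Taking for $K$ a ball shows that $Z$ is $(n-1)$-connected. Next take for $K$ a sequence of disjoint balls converging to a point, together with that point. We see that any sequence of spheres of dimension less than $n$ which shrinks to a point of $Z$ bounds a sequence of balls shrinking to that point. Thus $Z$ is locally $(n-1)$-connected.

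Now suppose that $g\leq1$ or $(g,p)=(2,0)$. By \eqref{eq:vcd} we have $v=n+1$, so $\dim Z=n$. Bestvina \cite{Be1} proved that a compact metric space is homeomorphic to $\mu^n$ if it has dimension $n$, is $(n-1)$-connected and locally $(n-1)$-connected, and has the property that any two maps of the $n$-ball can be approximated by maps with disjoint images. By Statement (\ref{i1}) and Proposition \ref{prop:ddp}, $Z$ is homeomorphic to $\mu^n$.

For $g\geq1$, Statement (\ref{i2}) is Proposition \ref{prop:sharp}. For $g=0$, it holds because $\mu^n$ is not locally $n$-connected.

Finally, suppose that $g\geq2$ and $(g,p)\neq(2,0)$. Then \eqref{eq:vcd} gives $\dim Z\geq n+1$. For $m\geq n+1$, the space $\mu^m$ is locally $n$-connected. By Statement (\ref{i2}), $Z$ is not homeomorphic to any $\mu^m$. This proves Statement (\ref{i3}) and the theorem. \qed

\end{document}
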